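# Smooth bumps without smooth norms: the spaces $L_p(X)$ and two separable counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deville, Gonzalo and Jaramillo determined when $L_p(L_q)$ has a $C^\infty$ bump function, and showed that it then has a $C^\infty$ norm. We determine, for every Banach space $X$, when $L_p(X)$ has a $C^\infty$ bump and when it has an equivalent $C^\infty$ norm. The two answers differ: there is a superreflexive space with an unconditional basis and a separating polynomial of degree four that has no equivalent $C^4$ norm. We also construct a separable space with a $C^\infty$ bump and no equivalent $C^2$ norm. Thus, for separable spaces, a $C^k$ bump implies a $C^k$ norm only when $k=1$.

## 1. Introduction

Spaces are real, polynomials are continuous, and derivatives are Fréchet derivatives. A *bump* is a function with bounded nonempty support. Smoothness of a norm means smoothness away from $0$. A $d$-homogeneous polynomial $P$ is *separating* if $P(x)\ge c\|x\|^d$ for some $c>0$ and all $x$.

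Following [DGJ], a function $f$ is *$T^p$-smooth* if at each point $x$ there is a polynomial $T$ of degree at most $p$ with $T(0)=0$ and
$$f(x+h)=f(x)+T(h)+o(\|h\|^p).$$
For integer $p$, this is implied by $p$-fold differentiability. It is preserved by composition with smooth functions of one variable.

### Previous results

Leonard and Sundaresan [LS] determined the differentiability of the canonical norm of $L_p(X)$. Deville, Gonzalo and Jaramillo [DGJ] treated all bumps and all equivalent norms when $X=L_q$. They proved that $L_p(L_q)$ has a $C^\infty$ bump if and only if $p,q$ are even integers and $q\mid p$. They also showed that bumps on $L_p(L_q)$ are never smoother than the canonical norm.

A $C^k$ norm always gives a $C^k$ bump. The converse is a long-standing problem for separable spaces; see [DGZ, HJ] for background. The following was known.

- For separable spaces the converse holds when $k=1$, since both properties are equivalent to separability of the dual [DGZ].
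- Haydon [H] found *nonseparable* spaces with a $C^\infty$ bump and no differentiable equivalent norm.
- A space that has a $C^\infty$ bump and does not contain $c_0$ has a separating polynomial (Deville [D]). A *convex* homogeneous separating polynomial gives an analytic norm; such norms are studied in [GJY].
- If a separable space has one $C^k$ norm, then $C^k$ norms are dense among its equivalent norms (Hájek and Talponen [HT]).

To my knowledge, the separable problem was open for every $k\ge2$, including $k=\infty$. It was also open whether a separating polynomial implies a $C^\infty$ norm, or a convex separating polynomial.

### New results

**Theorem A.** *Let $X\ne\{0\}$ be any Banach space, let $1<p<\infty$, and let $L_p(\mu)$ be infinite-dimensional.*

*(a) The following are equivalent:*

1. *$L_p(\mu;X)$ has a $T^p$-smooth bump;*
2. *$L_p(\mu;X)$ has a $C^\infty$ bump;*
3. *$p$ is an even integer and $X$ has a $p$-homogeneous separating polynomial.*

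*(b) The following are equivalent:*

1. *$L_p(\mu;X)$ has an equivalent $T^p$-smooth norm;*
2. *$L_p(\mu;X)$ has an equivalent real-analytic norm;*
3. *$p$ is an even integer and $X$ has a convex $p$-homogeneous separating polynomial.*

For infinite-dimensional $X=L_q$, both third conditions say that $p,q$ are even and $q\mid p$ (see [DGJ, Section III]). So Theorem A extends the characterization in [DGJ] to all $X$. In general, however, the two conditions differ.

**Theorem B.** *There is a superreflexive Banach space $Z$ with a $1$-unconditional basis such that:*

1. *$Z$ has a $4$-homogeneous separating polynomial, and hence a $C^\infty$ bump;*
2. *no equivalent norm on $Z$ is $T^4$-smooth, so none is four times differentiable;*
3. *the fourth power of the norm of $Z$ is $C^3$ with Lipschitz third derivative.*

In particular, $Z$ has no convex homogeneous separating polynomial of any degree. For every $p\in\{4,8,12,\dots\}$, the space $L_p(Z)$ has a $C^\infty$ bump by Theorem A, but has no equivalent $C^4$ norm because it contains $Z$. Part 3 shows that part 2 is sharp for $Z$.

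Without superreflexivity, the failure occurs at the lowest possible order.

**Theorem C.** *There is a separable Banach space $Y$ such that:*

1. *there is a real-analytic $f:Y\to\mathbb R$ with $f(x)\to\infty$ as $\|x\|\to\infty$, and hence $Y$ has a $C^\infty$ bump;*
2. *no equivalent norm on $Y$ is $T^2$-smooth, so none is twice differentiable.*

Theorem C answers the separable problem negatively for all $k\in\{2,3,\dots,\infty\}$. I do not know whether a superreflexive space with a $C^\infty$ bump can fail to have an equivalent $C^2$ or $C^3$ norm.

Besides textbook facts, we use only the following result.

**Stegall's principle** [S]. *Let $B$ be a closed ball in a reflexive space $S$. Let $F:B\to(-\infty,\infty]$ be lower semicontinuous, bounded below and not identically $\infty$. Then there are $g\in S^*$ of arbitrarily small norm such that $F+g$ attains its minimum on $B$.*

## 2. Proof of Theorem A

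Let $P$ be a $p$-homogeneous separating polynomial on $X$. By Hölder's inequality, $\widehat P(u)=\int P(u)\,d\mu$ is a $p$-homogeneous polynomial on $L_p(\mu;X)$, and it is separating. Composing it with a smooth cutoff gives a $C^\infty$ bump. If $P$ is convex, then $\widehat P^{1/p}$ is the Minkowski functional of the symmetric convex set $\{\widehat P\le1\}$, so it is an equivalent analytic norm. This proves $3\Rightarrow2$ in both parts, and $2\Rightarrow1$ is clear.

We prove $1\Rightarrow3$ in both parts together, calling them the *bump case* and the *norm case*. The idea of applying Stegall's principle on an $\ell_p$-sum of finite-dimensional spaces comes from [DGJ].

**Step 1: reduction to finite dimensions.** Let $E\subset X$ be a nonzero finite-dimensional subspace. Let $d(E)$ be the infimum of all $D$ for which some $p$-homogeneous polynomial $P_E$ on $E$ satisfies
$$\|v\|^p\le P_E(v)\le D\|v\|^p\qquad(v\in E).$$
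In the norm case we also require $P_E$ to be convex. If there is no such polynomial, put $d(E)=\infty$. This happens in particular when $p$ is not an even integer.

It suffices to prove that $\sup_E d(E)<\infty$. Indeed, $p$ is then even, and we can choose the $P_E$ with a common $D$. By polarization, their symmetric $p$-linear forms are uniformly bounded. Take their pointwise limit along an ultrafilter refining the order filter on the finite-dimensional subspaces. This gives a $p$-homogeneous separating polynomial on $X$, which is convex in the norm case.

Suppose instead that $d(E_n)\ge n$ for some subspaces $E_n$. Let $S$ be the countable $\ell_p$-sum in which every $E_n$ occurs infinitely often. It is reflexive and embeds isometrically in $\ell_p(X)$, hence in $L_p(\mu;X)$.

**Step 2: a minimum point.** In the bump case, translation and restriction give a $T^p$-smooth bump $b$ on $S$ with $b(0)\ne0$. Put $\varphi=b^{-2}$, with value $\infty$ where $b=0$. In the norm case, put $\varphi=N^{p+1}$, where $N$ is the given norm restricted to $S$. In both cases $\varphi$ has a Taylor expansion of order $p$ wherever it is finite. For $N^{p+1}$ at the origin, the Taylor polynomial is zero.

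The function $F=\varphi-\|\cdot\|^p$ is lower semicontinuous and bounded below. Outside a large ball it satisfies $F(z)-\|z\|>F(0)$. Stegall's principle therefore gives $g\in S^*$ with $\|g\|\le1$ such that $F+g$ has a global minimum at some point $x$. Hence, for all $h\in S$,
$$\frac{\varphi(x+h)+\varphi(x-h)}2-\varphi(x)\ \ge\ \frac{\|x+h\|^p+\|x-h\|^p}2-\|x\|^p. \tag{2.1}$$
Write the Taylor polynomial of $\varphi$ at $x$ as $\sum_{1\le j\le p}T_j$, where $T_j$ is $j$-homogeneous.

**Step 3: the terms of degree less than $p$ disappear.** Fix $n$, and let $J_1,J_2,\dots:E_n\to S$ be the embeddings onto the copies of $E_n$. We claim that
$$T_j(J_iv)\to0\quad\text{as }i\to\infty\qquad(v\in E_n,\ j<p). \tag{2.2}$$
This is classical (see [BF]), and we recall a proof.

Let $A$ be the symmetric form of $T_j$. Let $u_1,\dots,u_m$ be the vectors $J_iv$ for any $m$ distinct indices $i$. Take independent random signs $\varepsilon_r^{(l)}$ for $r\le m$ and $1\le l<j$, and put
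$$\varepsilon_r^{(j)}=\operatorname{sign}(T_j(u_r))\prod_{l<j}\varepsilon_r^{(l)}.$$
Then
$$\sum_{r\le m}|T_j(u_r)|=\mathbb E\,A\Big(\sum_r\varepsilon_r^{(1)}u_r,\dots,\sum_r\varepsilon_r^{(j)}u_r\Big)\le\|A\|\,m^{j/p}\|v\|^j.$$
The right side is $o(m)$, which proves (2.2).

**Step 4: the term of degree $p$.** Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For $v\in E_n$, put
$$\psi(v)=\lim_{i,\mathcal U}\Big[\frac{\varphi(x+J_iv)+\varphi(x-J_iv)}2-\varphi(x)\Big],$$
allowing the value $\infty$. The component of $x$ in $J_iE_n$ tends to zero, so (2.1) gives $\psi(v)\ge\|v\|^p$. In the norm case, $\psi$ is finite and convex.

Since $\|J_iv\|=\|v\|$, the Taylor remainder is $o(\|v\|^p)$ uniformly in $i$. The odd terms cancel, so (2.2) gives
$$P(v):=\lim_{t\downarrow0}\frac{\psi(tv)}{t^p}=
\begin{cases}\lim_{i,\mathcal U}T_p(J_iv)&\text{if $p$ is an even integer},\\ 0&\text{otherwise.}\end{cases}$$
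But $P(v)\ge\|v\|^p$. So $p$ is even, and $P$ is a $p$-homogeneous polynomial with $\|v\|^p\le P(v)\le\|T_p\|\|v\|^p$. In the norm case, $P$ is a limit of convex functions and hence convex. Thus $d(E_n)\le\|T_p\|$ for every $n$, a contradiction. ∎

## 3. Proof of Theorem B

We construct finite-dimensional spaces whose norms are uniformly equivalent to fourth roots of quartic polynomials, but not to fourth roots of convex ones.

Fix an integer $K\ge2$, and put $k=K^4$ and $\theta=1/K$. Give $\Omega=\{1,\dots,k\}^k$ the uniform probability. Let $E_s$ be conditional expectation given the coordinate $\omega_s$. For $x\in\mathbb R^\Omega$, with powers taken pointwise, define
$$W(x)=K^2(\mathbb Ex^2)^2+K^{-4}\,\mathbb Ex^4,\qquad V(x)=\sum_{s=1}^k\mathbb E\big[(E_sx^2-\mathbb Ex^2)^2\big],$$
$$P_K=W+V.$$
Then $P_K$ is a $4$-homogeneous polynomial, invariant under sign changes of the coordinates $x(\omega)$.

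### 3.1. $P_K$ is far from every convex quartic

**Lemma 1.** *If $R$ is a convex $4$-homogeneous polynomial on $\mathbb R^\Omega$ and $P_K\le R\le DP_K$, then $D\ge K/4$.*

*Proof.* Averaging over sign changes preserves the hypotheses. So we may assume that
$$R(x)=\sum_{\omega,\omega'}\beta(\omega,\omega')\,x(\omega)^2x(\omega')^2$$
with $\beta$ symmetric. Writing $e_\omega$ for the coordinate vectors, we have $\beta(\omega,\omega)=R(e_\omega)\ge0$. For $\omega\ne\omega'$, the convex function $t\mapsto R(e_\omega+te_{\omega'})$ has second derivative $4\beta(\omega,\omega')$ at $0$. So $\beta$ is a nonnegative measure on $\Omega^2$, and $R(1_A)=\beta(A\times A)$ for $A\subset\Omega$.

Let $A_{s,a}=\{\omega:\omega_s=a\}$. Direct computation gives, for $s\ne t$,
$$\begin{aligned}
P_K(1_\Omega)&=K^2+K^{-4}\le2K^2,\\
P_K(1_{A_{s,a}})&=K^2k^{-2}+k^{-2}+k^{-1}(1-k^{-1})\in[k^{-1},2k^{-1}],\\
P_K(1_{A_{s,a}\cap A_{t,b}})&=K^2k^{-4}+k^{-3}+2k^{-3}(1-k^{-1})\le4k^{-3}.
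\end{aligned}$$
Let $\nu(\omega,\omega')$ be the number of $s$ with $\omega_s=\omega'_s$. Thus $\nu=\sum_{s,a}1_{A_{s,a}\times A_{s,a}}$. The three estimates give
$$\beta(\Omega^2)\le2DK^2,\qquad\int\nu\,d\beta\ge k,\qquad\int\nu^2d\beta\le D\big(k^2\cdot2k^{-1}+k^4\cdot4k^{-3}\big)=6Dk.$$
By Cauchy–Schwarz, $k^2\le12D^2K^2k$. Hence $D^2\ge K^2/12$. ∎

### 3.2. $P_K^{1/4}$ is uniformly equivalent to a norm

Fix a $C^\infty$ probability density $\kappa$ supported in $[1,2]$, and let $M(t)=\int(t-r)_+^4\kappa(r)\,dr$. Then $M$ is $C^\infty$, convex and nondecreasing. For $t\ge0$ and $0\le j\le4$,
$$(t-2)_+^4\le M(t)\le(t-1)_+^4,\qquad|M^{(j)}(t)|\le24\,t^{4-j}1_{\{t>1\}}. \tag{3.1}$$
Define
$$\Phi(x)=\theta^2\sum_{s=1}^k\mathbb E\,M\Big(\sqrt{E_sx^2/\theta}\Big),\qquad G=W+\Phi.$$
Each map $x\mapsto\sqrt{(E_sx^2)(\omega)}$ is a Euclidean seminorm, and $M$ vanishes near $0$. So $G$ is convex and $C^\infty$. It is also invariant under sign changes.

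**Lemma 2.** *(i) If $P_K(x)\le1$, then $G(x)\le P_K(x)$.*

*(ii) If $G(x)\le1$, then $P_K(x)\le50\sqrt{G(x)}$.*

*Proof.* Put $y=x^2$, $m=\mathbb Ey$ and $f_s=E_sy-m$. We omit the argument $x$ from $W,V,\Phi,G,P_K$. In both parts $W\le1$, so $m\le\theta$.

(i) For $a\ge0$,
$$\theta^2M(\sqrt{a/\theta})\le(\sqrt a-\sqrt\theta)_+^4\le(a-\theta)_+^2\le(a-m)^2.$$
Taking $a=E_sy$ gives $\Phi\le V$.

(ii) We split into large and small values, in the spirit of Rosenthal's inequality [R]. Put
$$g_s=f_s1_{\{f_s\le16\theta\}},\qquad V_0=\sum_s\mathbb Eg_s^2.$$
Where $f_s>16\theta$, the number $a=E_sy$ satisfies $a\ge f_s>16\theta$. Therefore
$$\theta^2M(\sqrt{a/\theta})\ge(\sqrt a-2\sqrt\theta)^4\ge a^2/16\ge f_s^2/16.$$
It follows that
$$V\le V_0+16\Phi. \tag{3.2}$$

Since $f_s\ge-\theta$, we have $|g_s|\le16\theta\le8$. The variable $\xi_s=g_s-\mathbb Eg_s$ depends only on $\omega_s$. So the $\xi_s$ are independent, centred and bounded by $b=16$, and $\sum_s\mathbb E\xi_s^2\le V_0$.

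Let $\xi=\sum_s\xi_s$. In the expansion of $\mathbb E\xi^6$, only the multiplicity patterns $(6)$, $(4,2)$, $(3,3)$ and $(2,2,2)$ contribute. They correspond to $1$, $15$, $10$ and $15$ partitions of six elements. Hence
$$\mathbb E\xi^6\le b^4V_0+25b^2V_0^2+15V_0^3\le15(V_0+b^2)^3.$$
By Hölder's inequality,
$$\|y\|_{6/5}\le\|y\|_1^{2/3}\|y\|_2^{1/3}=(K\|y\|_1)^{2/3}(K^{-2}\|y\|_2)^{1/3}\le\sqrt W.$$
Also $\mathbb E(y\xi_s)=\mathbb E(f_sg_s)=\mathbb Eg_s^2$. Consequently,
$$V_0^2=(\mathbb E\,y\xi)^2\le\|y\|_{6/5}^2\|\xi\|_6^2\le3W(V_0+b^2).$$
This gives $V_0\le3W+b\sqrt{3W}\le3W+28\sqrt W$. Using (3.2) and $G\le1$, we conclude that
$$P_K\le4W+16\Phi+28\sqrt W\le16G+28\sqrt G\le50\sqrt G.\qquad∎$$

Put $\eta=200^{-2}$, and let $N_K$ be the Minkowski functional of $\{G\le\eta\}$. By Lemma 2,
$$\{P_K\le\eta\}\subset\{G\le\eta\}\subset\{P_K\le1/4\}.$$
Thus $N_K$ is a $1$-unconditional norm, and
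$$\eta N_K^4\le P_K\le\tfrac14N_K^4. \tag{3.3}$$
Let $X_K=(\mathbb R^\Omega,N_K)$.

### 3.3. Uniform derivative bounds

Below, $C$ denotes constants independent of $K$. Norms of derivatives are computed in $X_K$.

**Lemma 3.** *The norm $N_K$ is $C^\infty$ away from $0$, and $\|D^j(N_K^4)(x)\|\le CN_K(x)^{4-j}$ for $x\ne0$ and $0\le j\le4$.*

*Proof.* A Euclidean norm satisfies $\|D^j|\cdot|(v)\|\le C_j|v|^{1-j}$, with $C_j$ independent of the dimension. By (3.1) and the chain rule, the fourth derivative of $v\mapsto\theta^2M(|v|/\sqrt\theta)$ therefore has norm at most $C1_{\{|v|^2>\theta\}}$.

Let $N_K(x)\le1$, and put $B_s=\{E_sx^2>\theta\}$. By (3.3), $\mathbb Ex^2\le\theta/2$ and $V(x)\le1/4$. Chebyshev's inequality gives
$$\sum_s\mathbb P(B_s)\le4K^2V(x)\le K^2.$$
Since $(E_sh^2)^2\le2(E_sh^2-\mathbb Eh^2)^2+2(\mathbb Eh^2)^2$, we obtain
$$|D^4\Phi(x)[h,h,h,h]|\le C\sum_s\mathbb E\big[1_{B_s}(E_sh^2)^2\big]\le2C\big(V(h)+K^2(\mathbb Eh^2)^2\big)\le2CP_K(h).$$
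Also $D^4W(x)[h,h,h,h]=24W(h)$. By (3.3) and polarization, $\|D^4G\|\le C$ on the unit ball. The derivatives of $G$ of order at most three vanish at $0$, so they too are bounded by $C$ on the unit ball.

On the unit sphere, convexity gives $DG(x)[x]\ge G(x)=\eta$. The implicit function theorem, applied to $G(x/N_K(x))=\eta$, shows that $N_K$ is $C^\infty$ away from $0$. Differentiating this identity expresses each $D^jN_K(x)$, for $j\le4$ and $N_K(x)=1$, through derivatives of $G$ of order at most four and powers of $1/DG(x)[x]$. So these derivatives are bounded independently of $K$. Homogeneity finishes the proof. ∎

In particular, $N_K^4$ is $C^3$ on all of $X_K$, and its third derivative is $C$-Lipschitz.

### 3.4. The space $Z$

Let $(K_i)$ list every integer $K\ge2$ infinitely often, and put
$$Z=\Big(\bigoplus_iX_{K_i}\Big)_{\ell_4}.$$
The coordinate vectors form a $1$-unconditional basis. By (3.3), polarization and Hölder's inequality, $P(z)=\sum_iP_{K_i}(z_i)$ is a $4$-homogeneous polynomial with $P(z)\ge\eta\|z\|^4$. This proves part 1.

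The space $Z$ is isometric to $\ell_4(Z)$. If it had an equivalent $T^4$-smooth norm, Theorem A(b) would give a convex $4$-homogeneous separating polynomial $R$ on $Z$. After rescaling, $P\le R\le DP$ for some finite $D$. Restricting to $X_K$ with $K>4D$ contradicts Lemma 1. This proves part 2.

For $0\le j\le3$, define
$$L_j(z)[h^1,\dots,h^j]=\sum_iD^j(N_{K_i}^4)(z_i)[h_i^1,\dots,h_i^j].$$
By Lemma 3 and Hölder's inequality, these are bounded multilinear forms and $L_3$ is Lipschitz. Taylor's formula in each summand, followed by Hölder's inequality, gives
$$\|L_j(z+h)-L_j(z)-L_{j+1}(z)[h]\|\le C(\|z\|+\|h\|)^{2-j}\|h\|^2\qquad(j=0,1,2).$$
Thus $L_j=D^j(\|\cdot\|^4)$, which proves part 3. In particular the norm is uniformly smooth, so $Z$ is superreflexive. ∎

## 4. Proof of Theorem C

The second derivative of a convex function is nonnegative, whereas a bump can be built from an indefinite quadratic form. Quadratic forms that are dominated by no continuous nonnegative form were studied by Kalton, Konyagin and Veselý [KKV]. We construct such a form whose negative part is controlled by a $c_0$-type norm, and then use it to define the space.

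### 4.1. The blocks

For $n\ge1$, let $\Gamma_n=\mathbb F_2^{4n}\times\mathbb F_2^{4n}$, so that $|\Gamma_n|^{1/2}=16^n$. We use the standard bent function $\sigma(s,t)=(-1)^{s\cdot t}$. Summing first over $t$ gives
$$\sum_{(s,t)\in\Gamma_n}(-1)^{s\cdot t+a\cdot s+b\cdot t}=16^n(-1)^{a\cdot b}. \tag{4.1}$$
Taking $a=b=0$ shows that $\Gamma_n^+=\{\sigma=1\}$ contains at least half of $\Gamma_n$.

The Euclidean space $F_n=\mathbb R^{\Gamma_n}$ has two orthonormal bases: the coordinate basis $(e_\gamma)$ and the Walsh basis $(w_\xi)$, where $w_\xi(\gamma)=16^{-n}(-1)^{\xi\cdot\gamma}$. Define
$$q_n(x,y)=\sum_{\gamma\in\Gamma_n}\sigma(\gamma)x(\gamma)y(\gamma),\qquad q_n(x)=q_n(x,x).$$
By the definitions and (4.1), for all $\gamma,\xi,\zeta$,
$$|q_n(e_\gamma,w_\xi)|=|q_n(w_\xi,w_\zeta)|=16^{-n}. \tag{4.2}$$
Let $|\cdot|_n$ be the norm on $F_n$ whose unit ball is the polytope
$$2^n\operatorname{conv}\big(\{\pm e_\gamma:\gamma\in\Gamma_n^+\}\cup\{\pm w_\xi:\xi\in\Gamma_n\}\big).$$

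**Lemma 4.** *For all $z\in F_n$, we have $q_n(z)\ge-4^{-n}|z|_n^2$.*

*Proof.* Let $|z|_n\le1$. Write $z=2^n(u+v)$, where $u=\sum_{\gamma\in\Gamma_n^+}\alpha_\gamma e_\gamma$, $v=\sum_\xi\beta_\xi w_\xi$ and $\|\alpha\|_1+\|\beta\|_1\le1$. Then $q_n(u)\ge0$, so (4.2) gives
$$q_n(z)\ge-4^n16^{-n}\big(2\|\alpha\|_1\|\beta\|_1+\|\beta\|_1^2\big)\ge-4^{-n}.\qquad∎$$

### 4.2. The space $Y$

On the algebraic direct sum $Y_0=\bigoplus_nF_n$, put
$$|x|=\max_n|x_n|_n,\qquad Q(x,y)=\sum_nq_n(x_n,y_n),\qquad Q(x)=Q(x,x).$$
By Lemma 4,
$$Q(x)\ge-\tfrac13|x|^2. \tag{4.3}$$
Let $U=\{x\in Y_0:|x|\le1,\ Q(x)\le1\}$. For $x,y\in U$, (4.3) gives
$$-\tfrac43\le Q(x\pm y)\le2\pm2Q(x,y).$$
Hence $|Q(x,y)|\le2$ on $U\times U$. By bilinearity, the same bound holds on $\operatorname{conv}U\times\operatorname{conv}U$. Therefore
$$U\subset\operatorname{conv}U\subset\sqrt2\,U.$$
So the Minkowski functional $\|\cdot\|$ of $\operatorname{conv}U$ is a norm, and
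$$\|x\|^2\le\max\{Q(x),|x|^2\}\le2\|x\|^2,\qquad|Q(x,y)|\le2\|x\|\|y\|. \tag{4.4}$$
Let $Y$ be the completion of $(Y_0,\|\cdot\|)$. It is separable. Both $Q$ and $|\cdot|$ extend continuously to $Y$, and (4.3) and (4.4) remain valid there.

### 4.3. A coercive analytic function

Each $|\cdot|_n$ is the maximum of the absolute values of finitely many linear functionals. Regard these as functionals on $Y_0$, and list them block by block as $\phi_1,\phi_2,\dots$. By (4.4), they extend to $Y$ with $\|\phi_i\|\le\sqrt2$. By density, every $x\in Y$ satisfies
$$\phi_i(x)\to0,\qquad|x|=\max_i|\phi_i(x)|.$$
Using the standard analytic function $\sum_it_i^{2i}$ on $c_0$ (see [FPWZ]), define
$$f(x)=Q(x)+\sum_{i\ge1}\phi_i(x)^{2i}.$$
For fixed $x$, we have $|\phi_i(x)|+\|\phi_i\|/8\le1/2$ for all large $i$. So the expansion of $f(x+h)$ in homogeneous polynomials of $h$ converges absolutely and uniformly for $\|h\|\le1/8$. Thus $f$ is real-analytic.

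The series is at least $|x|^2-1$. By (4.3) and (4.4),
$$f(x)\ge Q(x)+|x|^2-1\ge\tfrac23\max\{Q(x),|x|^2\}-1\ge\tfrac23\|x\|^2-1.$$
Take $\chi\in C^\infty(\mathbb R)$ with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. Then $\chi\circ f$ is a $C^\infty$ bump. This proves part 1.

### 4.4. There is no $T^2$-smooth norm

Let $\Sigma_n=\{\pm e_\gamma:\gamma\in\Gamma_n^+\}\subset F_n\subset Y$. Suppose $u_i\in\Sigma_{n_i}$, where the $n_i$ are distinct. By the definitions and (4.4), all finite linear combinations satisfy
$$Q\Big(\sum r_iu_i\Big)=\sum r_i^2,\qquad\Big\|\sum r_iu_i\Big\|^2\le\sum r_i^2. \tag{4.5}$$

**Lemma 5.** *If $R$ is a continuous nonnegative quadratic form on $Y$, then $\min_{u\in\Sigma_n}R(u)\le2\cdot4^{-n}\|R\|$.*

*Proof.* For $\xi\in\Gamma_n$, we have $|w_\xi|\le2^{-n}$ and $Q(w_\xi)\le16^{-n}$. Hence $\|w_\xi\|\le2^{-n}$. Computing the trace of $R|_{F_n}$ in the two orthonormal bases gives
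$$\sum_{\gamma\in\Gamma_n^+}R(e_\gamma)\le\sum_{\gamma\in\Gamma_n}R(e_\gamma)=\sum_{\xi\in\Gamma_n}R(w_\xi)\le|\Gamma_n|\,4^{-n}\|R\|.$$
The first inequality uses $R\ge0$. Since $|\Gamma_n^+|\ge|\Gamma_n|/2$, the lemma follows. ∎

Suppose that $N$ is an equivalent $T^2$-smooth norm on $Y$, and put $H=N^2$. After rescaling $N$, we may assume that $H\ge2Q$. Call $r\in(0,1]$ *admissible at $x$* if, for infinitely many $n$, there is $u\in\Sigma_n$ with
$$H(x+ru)\le H(x)+r^2.$$

**Claim.** *For each $x\ne0$, some $r\in(0,1]$ is admissible at every point of a neighbourhood of $x$.*

To prove this, write
$$H(x+h)=H(x)+\ell(h)+R(h)+o(\|h\|^2),$$
with $\ell$ linear and $R$ quadratic. Convexity of $H$ gives $R\ge0$. Choose $r\in(0,1]$ so that the remainder is at most $r^2/4$ whenever $\|h\|\le r$.

For every large $n$, Lemma 5 gives $u\in\Sigma_n$ with $R(u)\le1/4$. Changing its sign if necessary, we also have $\ell(u)\le0$. Since $\|u\|\le1$,
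$$H(x+ru)\le H(x)+r^2/2.$$
The function $H$ is Lipschitz on bounded sets. So $H(x'+ru)\le H(x')+r^2$ for all $x'$ in a neighbourhood of $x$ that does not depend on $u$. This proves the claim.

For $x\ne0$, let $\rho(x)>0$ be the supremum of the numbers admissible at $x$. We construct points $x_j=\sum_{i\le j}r_iu_i$ inductively. Start with $n_1=1$, $r_1=1$ and any $u_1\in\Sigma_1$. Given $x_j$, choose an admissible $r_{j+1}\ge\rho(x_j)/2$. Then choose $n_{j+1}>n_j$ and $u_{j+1}\in\Sigma_{n_{j+1}}$ such that
$$H(x_j+r_{j+1}u_{j+1})\le H(x_j)+r_{j+1}^2.$$
By (4.5), $Q(x_j)\ge1$. So each $x_j$ is nonzero and the construction continues. Moreover,
$$2\sum_{i\le j}r_i^2=2Q(x_j)\le H(x_j)\le H(x_1)+\sum_{i\le j}r_i^2.$$
Hence $\sum_ir_i^2<\infty$.

By (4.5), $(x_j)$ converges to some $x$ with $Q(x)\ge1$, so $x\ne0$. The claim at $x$ gives $\liminf_j\rho(x_j)>0$. But $\rho(x_j)\le2r_{j+1}\to0$. This contradiction proves part 2. ∎

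## References

- [BF] R. Bonic and J. Frampton, *Smooth functions on Banach manifolds*, J. Math. Mech. 15 (1966), 877–898.
- [D] R. Deville, *Geometrical implications of the existence of very smooth bump functions in Banach spaces*, Israel J. Math. 67 (1989), 1–22.
- [DGJ] R. Deville, R. Gonzalo and J. A. Jaramillo, *Renormings of $L^p(L^q)$*, arXiv:math/9804002.
- [DGZ] R. Deville, G. Godefroy and V. Zizler, *Smoothness and Renormings in Banach Spaces*, Longman, 1993.
- [FPWZ] M. Fabian, D. Preiss, J. H. M. Whitfield and V. Zizler, *Separating polynomials on Banach spaces*, Quart. J. Math. Oxford 40 (1989), 409–422.
- [GJY] R. Gonzalo, J. A. Jaramillo and D. Yáñez, *Asymptotic smoothness, convex envelopes and polynomial norms*, arXiv:1512.05407.
- [H] R. Haydon, *Trees in renorming theory*, Proc. London Math. Soc. 78 (1999), 541–584.
- [HJ] P. Hájek and M. Johanis, *Smooth Analysis in Banach Spaces*, De Gruyter, 2014.
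- [HT] P. Hájek and J. Talponen, *Smooth approximations of norms in separable Banach spaces*, arXiv:1105.6046.
- [KKV] N. Kalton, S. V. Konyagin and L. Veselý, *Delta-semidefinite and delta-convex quadratic forms in Banach spaces*, arXiv:math/0605549.
- [LS] I. E. Leonard and K. Sundaresan, *Geometry of Lebesgue–Bochner function spaces—smoothness*, Trans. Amer. Math. Soc. 198 (1974), 229–251.
- [R] H. P. Rosenthal, *On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables*, Israel J. Math. 8 (1970), 273–303.
- [S] C. Stegall, *Optimization of functions on certain subsets of Banach spaces*, Math. Ann. 236 (1978), 171–176.
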